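\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{fact}{Fact}
\newtheorem{ques}{Question}
\newtheorem*{coro}{Corollary}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}

\newcommand{\partn}[1]{{\smallskip \noindent \textbf{#1.}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\CC}{\overline{\C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bif}{\mathrm{bif}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Poly}{Poly}

\begin{document}

\title[Bifurcation currents and non-uniform hyperbolicity]{Bifurcation currents detect non-uniform hyperbolicity}
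\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the topological Collet-Eckmann condition in parameter space.
Let $f$ be a rational map, other than a flexible Latt\`es map, with exactly $k$ critical points outside its attracting basins.
We show that $f$ satisfies this condition if and only if the $k$-th power of the bifurcation current gives the ball of radius $r$ around $f$ a mass that is at least a power of $r$.
In particular, the bifurcation measure has finite upper pointwise dimension at $f$ precisely when $f$ is topologically Collet-Eckmann and its Julia set is the sphere.

The proof gives a quantitative form of transversality at these maps, with no assumption on derivatives along critical orbits, on recurrence, or on multiplicities.
\end{abstract}

\maketitle

\section{Introduction}
The Topological Collet-Eckmann condition can be read from the dynamical plane of a rational map in many ways, see~\cite{PRS03}.
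One of them, found by Rivera-Letelier, involves only the maximal entropy measure: the condition holds exactly when each ball centered in the Julia set has mass at least a fixed power of its radius~\cite[Theorem~B]{Riv10}.

In parameter space the role of the maximal entropy measure is played by the bifurcation measure, which for quadratic polynomials is, up to a constant factor, the harmonic measure of the Mandelbrot set.
Graczyk and \'Swi\k{a}tek~\cite{GS00} and Smirnov~\cite{Smi00} showed that almost every parameter for this harmonic measure is Collet-Eckmann.
Ji and Xie~\cite{JX26} and Bianchi and He~\cite{BH26} have recently extended this to rational maps of every degree.
In this paper we show that bifurcations and non-uniform hyperbolicity are related by an equivalence that holds parameter by parameter.

Let $f$ be a rational map of degree $d \ge 2$ with Julia set $J(f)$.
Given $r > 0$, write $\deg_r(x, n)$ for the degree of $f^n$ on the component of $f^{-n}(B(f^n(x), r))$ that contains $x$.
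We say $f$ is \emph{Topological Collet-Eckmann (TCE)} if there are $r > 0$, $D \ge 1$ and $\theta > 0$ such that for every $x \in J(f)$ the set $\{ n : \deg_r(x, n) \le D \}$ has lower density at least $\theta$.

Let $\cM$ be either the space $\Rat_d$ of rational maps of degree $d$, or the space $\Poly_d$ of monic centered polynomials of degree $d$.
Put $m = \dim \cM$ and endow $\cM$ with a K\"ahler form $\beta$.
The Lyapunov exponent $L(f)$ of the maximal entropy measure $\rho_f$ is a continuous plurisubharmonic function of $f$, and $T_{\bif} = dd^c L$ is the \emph{bifurcation current}~\cite{DeM03,BB07}.
Call a critical point \emph{free} if it is not in the basin of an attracting cycle, and let $k(f)$ be the number of free critical points of $f$, counted with multiplicity.
The measure
$$ \sigma_k := T_{\bif}^k \wedge \beta^{m - k} $$
vanishes near $f$ when $k > k(f)$.
Our main result concerns the borderline value of $k$.

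\begin{theoalph}\label{t:mass}
Let $f \in \cM$ be a map that is not a flexible Latt\`es map, and put $k = k(f)$.
Then $f$ is TCE if and only if there are $C > 0$ and $\alpha > 0$ such that for every small $r > 0$,
$$ \sigma_k(B(f, r)) \ge C r^{\alpha}. $$
\end{theoalph}

The inequality says that the upper pointwise dimension of $\sigma_k$ at $f$, namely $\limsup_{r \to 0} \ln \sigma_k(B(f, r)) / \ln r$, is finite.
The \emph{bifurcation measure} is the measure $\mu_{\bif} = (dd^c L)^{2d - 2}$ on the moduli space of rational maps, where we take balls in orbifold charts.

\begin{coro}
\
\begin{enumerate}
\item[1.]
Suppose $f \in \Rat_d$ is not a flexible Latt\`es map.
Then $\mu_{\bif}$ has finite upper pointwise dimension at the class of $f$ if and only if $f$ is TCE and $J(f) = \CC$.
\item[2.]
The harmonic measure of the Mandelbrot set has finite upper pointwise dimension at a boundary point $c$ if and only if $f(z) = z^2 + c$ is Collet-Eckmann, that is, $\liminf_{n \to \infty} \frac{1}{n} \ln |(f^n)'(c)| > 0$.
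\end{enumerate}
\end{coro}

Every Radon measure on a manifold has finite upper pointwise dimension almost everywhere.
So the corollary contains the theorem of Graczyk, \'Swi\k{a}tek and Smirnov, as well as the fact that $\mu_{\bif}$-almost every rational map is TCE.

\subsection{Activity and transversality}
Each implication of Theorem~\ref{t:mass} comes from a statement that does not involve currents.
Let $(f_\la)$ be a holomorphic family of rational maps parametrized by a ball $\Lambda$ centered at $0$.
A \emph{marked critical point} is a holomorphic map $c : \Lambda \to \CC$ such that $c(\la)$ is critical for $f_\la$.
Put $v(\la) = f_\la(c(\la))$.
We say $c$ is \emph{exponentially active} if there are $a > 0$ and $\delta_0 > 0$ such that for every large $n$ some $\la$ satisfies
\begin{equation}\label{e:active}
|\la| \le e^{-an} \quad \text{and} \quad \dist(f_\la^n(v(\la)), f_0^n(v(0))) \ge \delta_0.
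\end{equation}

\begin{theoalph}\label{t:active}
Let $(f_\la)$ be any holomorphic family of rational maps of degree at least two.
If each free critical point of $f_0$ is the value at $0$ of an exponentially active marked critical point, then $f_0$ is TCE.
\end{theoalph}

For the converse, let $\Lambda$ be the space of maps in $\cM$ close to $f$, with the $k$ critical points that come from the free critical points of $f$ marked.
We may identify it with a ball in $\C^m$, so that $f_0 = f$ (Lemma~\ref{l:marking}).
Denote the marked critical values by $v_1(\la), \ldots, v_k(\la)$ and put
$$ \xi_n^i(\la) := f_\la^n(v_i(\la)). $$
We write $\| \cdot \|$ for the maximum norm.

\begin{theoalph}\label{t:large scale}
Let $f \in \cM$ be a TCE map that is not a flexible Latt\`es map, with $k = k(f) \ge 1$.
Then there are constants $\kappa, \eta, D' > 0$ and a holomorphic map $\Psi : \Lambda \to \C^{m - k}$, vanishing at $0$ and depending only on $f_\la$, with the following property.
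For every large $N$ there are $n \le N$ and a connected open neighborhood $Q$ of $0$ such that $\diam(Q) \le e^{-\kappa N}$ and such that
$$ (\Psi, \xi_n^1, \ldots, \xi_n^k) : Q \to \{ \| w \| < 2^{-n} \} \times \prod_{i = 1}^k B(\xi_n^i(0), \eta) $$
is a proper map of degree at most $D'$.
\end{theoalph}

The map $\Psi$ records the conformal invariants of the attracting basins and a normalization of the coordinate.

The difficulty in Theorem~\ref{t:active} is that a perturbation can be amplified along a final segment of a critical orbit, even if the orbit as a whole is not expanding.
We deal with this through a backward stability estimate that is valid for every rational map (Proposition~\ref{p:stability}).
The difficulty in Theorem~\ref{t:large scale} is that the derivative along a critical orbit of a TCE map need not grow, so the series on which transversality is usually based need not converge.
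We use a parapuzzle in several variables instead.
Rigidity shows that its pieces shrink to a point.
A topological argument then bounds the degrees in parameter space by the degrees in the dynamical plane, and the Schwarz lemma makes the shrinking exponential.

We do not know whether the inequality of Theorem~\ref{t:mass} holds at flexible Latt\`es maps, which do belong to the support of $\mu_{\bif}$~\cite{BG13}.
The characterization of semi-hyperbolicity in~\cite[Theorem~A]{Riv10} suggests another problem.
\begin{ques}
In the setting of Theorem~\ref{t:mass}, is $f$ semi-hyperbolic exactly when there is $C$ such that $0 < \sigma_k(B(f, 2r)) \le C \sigma_k(B(f, r))$ for all small $r$?
\end{ques}

\subsection{Notes and references}
Dujardin and Favre proved that almost every polynomial for the bifurcation measure is TCE~\cite{DF08}.
At typical parameters the results of~\cite{BH26,JX26} are finer than ours: they give the Lyapunov exponents of the critical values, and~\cite{BH26} computes the pointwise dimension.
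For the Mandelbrot set, \cite{BH26} also expresses the pointwise dimensions at each boundary point in terms of escape times.

Membership in the support of bifurcation currents was proved for strictly postcritically finite maps by Buff and Epstein~\cite{BE09} and for Misiurewicz maps by Gauthier~\cite{Gau12}.
Astorg, Gauthier, Mihalache and Vigny derived it from a ``large scale condition'', which they verified for Collet-Eckmann maps with simple critical points under additional hypotheses on recurrence~\cite{AGMV19}.
Theorem~\ref{t:large scale} is a quantitative form of their condition, and~\S\ref{s:mass} is a quantitative form of their deduction.
For transversality under summability see~\cite{Lev14}, and for the similarity between the Mandelbrot set and Julia sets under related hypotheses see~\cite{Riv00}.

The proof of Proposition~\ref{p:stability} builds on an idea of Levin, Przytycki and Shen, who bounded the contraction along an orbit by showing that too much of it creates an attracting cycle~\cite{LPS16}.
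In~\S\ref{s:active} we use the shrinking neighborhoods of Przytycki~\cite{Prz98} and the counting of shadows of Przytycki and Rohde~\cite{PRo98}.
The nice sets of~\S\ref{s:puzzle} are a variant of those in~\cite{PRi07}.
Parapuzzles in one variable go back to Branner, Hubbard and Yoccoz, see also~\cite{Lyu00}.

\section{Preliminaries}
We scale the spherical metric so that $\CC$ has diameter $1$.
For $y \in \CC$ we choose a rotation $\zeta_y$ of $\CC$ sending $y$ to $0$; it maps $B(y, 1/2)$ onto the unit disk $\D$.
Throughout, $f$ has degree $d \ge 2$ and $J = J(f)$.

The components of the preimage of a domain $V$ under $f^n$ are its \emph{pull-backs} by $f^n$.
If $V$ is small, its pull-backs by $f$ have diameter $O(\diam(V)^{1/d})$.
If $V$ is simply connected, so is a pull-back $W$ by $f$, provided that $V$ is small or that $W$ contains no critical point.

\subsection{Critical points}
Let $\Crit'(f)$ be the set of critical points in $J$.
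Put $p(x) := - \ln \dist(x, \Crit'(f))$, and $p := 0$ if this set is empty.
For $\eps > 0$ put
$$ S_\eps(x, n) := \# \{ 0 \le j < n : p(f^j(x)) \ge \eps (n - j) \}. $$

\begin{lemm}\label{l:recurrence}
There is $C_f > 0$ such that for all $x \in J$, $N \ge 1$, $s > 0$ and $\eps > 0$,
\begin{gather*}
\# \{ 0 \le j < N : p(f^j(x)) \ge s \} \le C_f (1 + N/s), \\
\sum_{n = 1}^N S_\eps(x, n) \le C_f (1 + 1/\eps) N.
\end{gather*}
\end{lemm}
\begin{proof}
By~\cite[Lemma~2.3]{DPU96}, after removing at most $\# \Crit'(f)$ terms the sum $\sum_{j < N} p(f^j(x))$ is bounded by $N$ times a constant depending only on $f$.
The first inequality is immediate.
For the second, note that an index $j$ is counted in $S_\eps(x, n)$ for at most $\min \{ N, p(f^j(x))/\eps \}$ values of $n \le N$.
\end{proof}

\subsection{TCE maps}\label{ss:TCE}
Suppose $f$ is TCE.
By~\cite{PRS03} there are $r_0 > 0$ and $\chi > 0$ such that every pull-back $W$ by $f^n$ of a ball of radius $r_0$ centered in $J$ satisfies
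\begin{equation}\label{e:ESC}
\diam(W) \le e^{-\chi n}.
\end{equation}
Moreover, all periodic points in $J$ are repelling and the Fatou set is a union of attracting basins.
So the free critical points are those in $J$.
By~\eqref{e:ESC}, the diameters of all the pull-backs of a ball centered in $B(J, r_0/2)$ tend to $0$ uniformly with its radius.
We take $r_0$ so small that the pull-backs in~\eqref{e:ESC} are simply connected, have diameter less than $1/10$, and contain no critical point of the Fatou set.

\begin{lemm}\label{l:good times}
Let $f$ be TCE.
For each $\theta > 0$ there is $D$ such that for all $x \in J$ and $N \ge 1$, at most $\theta N$ integers $n \in [1, N]$ satisfy $\deg_{r_0}(x, n) > D$.
\end{lemm}
\begin{proof}
By~\eqref{e:ESC} we have $\deg_{r_0}(x, n) \le d^{S_\chi(x, n)}$.
Now apply Lemma~\ref{l:recurrence}.
\end{proof}

We need the following rigidity theorem of Ha\"{\i}ssinsky~\cite{Hai01}, see also~\cite{PRo99}.
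For Latt\`es maps that are not flexible it is part of Thurston's rigidity theorem.
\begin{fact}\label{f:rigidity}
Let $f$ be a TCE map that is not a flexible Latt\`es map.
If an orientation preserving homeomorphism of $\CC$ conjugates $f$ to a rational map and is conformal on the Fatou set of $f$, then it is a M\"obius transformation.
\end{fact}

\subsection{Bifurcation currents}\label{ss:currents}
We recall some standard facts, see~\cite{DeM03,DF08} and~\cite[\S2]{AGMV19}.
Consider a holomorphic family over a small ball $\Lambda \subset \C^m$, with $f_0 = f$ and with marked critical points $c_1, \ldots, c_k$, and define $\xi_n^i$ as above.
If $\omega$ is the Fubini-Study form, then $d^{-n} (\xi_n^i)^* \omega$ converges to a positive closed current $T_i$, with uniform convergence of potentials.
In particular $T_i \wedge T_i = 0$.
Reading the Green function of the family in the coordinate $\zeta_y$ gives a plurisubharmonic function $g_y$ on $\Lambda \times \D$ such that $dd^c g_y(0, \cdot) = (\zeta_y)_* \rho_f$ and
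\begin{equation}\label{e:potential}
d^n T_i = dd^c \, g_y(\la, \zeta_y(\xi_n^i(\la))) \quad \text{wherever } \xi_n^i(\la) \in B(y, 1/2).
\end{equation}
The functions $g_y$ are bounded and uniformly continuous, uniformly in $y$.

\begin{lemm}\label{l:CLN}
If $T_1 \wedge \cdots \wedge T_k \wedge (dd^c |\la|^2)^{m - k}$ has finite upper pointwise dimension at $0$, then each $c_i$ is exponentially active.
\end{lemm}
\begin{proof}
Suppose $B(0, r)$ has mass at least $r^\alpha$ for small $r$, and take $0 < a < (\ln d)/\alpha$.
If~\eqref{e:active} fails for $c_i$ at time $n$ with $\delta_0 = 1/2$, then by~\eqref{e:potential} the current $T_i$ has a potential of size $O(d^{-n})$ on $B(0, e^{-an})$.
By the Chern-Levine-Nirenberg inequality, the mass of $B(0, e^{-an}/2)$ is $O(d^{-n})$.
This is impossible for large $n$.
\end{proof}

\begin{lemm}\label{l:marking}
Let $f \in \cM$ and let $\Lambda$ be the space of marked maps defined before Theorem~\ref{t:large scale}.
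Then $\Lambda$ is smooth of dimension $m$ near the point $0$ above $f$.
The map $\pi(\la) = f_\la$ is a finite branched covering onto a neighborhood of $f$, it satisfies $|\la| = O(\dist(f_\la, f)^{1/(2d)})$, and
\begin{equation}\label{e:product}
\pi^* \sigma_k = k! \, d^{-k} \, T_1 \wedge \cdots \wedge T_k \wedge \pi^* \beta^{m - k}.
\end{equation}
\end{lemm}
\begin{proof}
For polynomials, smoothness is seen by factoring the derivative.
For rational maps, choose a coordinate in which $\infty$ is neither a critical point nor a critical value.
A free critical point $c$ of multiplicity $\mu$ imposes $\mu$ equations, which say that the derivative vanishes modulo $(z - c_1) \cdots (z - c_\mu)$.
In the direction $(\dot f, \dot c_1, \ldots, \dot c_\mu)$ their differential is
$$ \dot f' + A \, (\dot c_1 + \cdots + \dot c_\mu)(z - c)^{\mu - 1} \mod (z - c)^\mu, \quad \text{with } A \ne 0. $$
Here $\dot f$ is an arbitrary polynomial of degree at most $2d$, divided by the square of the denominator of $f$.
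The multiplicities add up to at most $2d - 2$, so the jets of order $\mu - 1$ of $\dot f$ at all the free critical points can be prescribed.
Hence the differential is surjective and $\Lambda$ is smooth.

The assertions on $\pi$ are the usual properties of the roots of a polynomial as functions of its coefficients.
By DeMarco's formula $\pi^* T_{\bif} = d^{-1} \sum_i T_i$, since attracted critical points do not contribute.
This gives~\eqref{e:product}.
\end{proof}

\subsection{Proper maps of bounded degree}
\begin{lemm}\label{l:Schwarz}
For each $D$ there is $\theta(D) \in (0, 1)$ with the following property.
Let $Q \subset \C^m$ be a bounded domain and $G : Q \to \D^m$ a proper holomorphic map of degree at most $D$.
Then every connected set $E \subset Q$ on which $\| G \| \le \theta(D)$ satisfies $\diam(E) \le \diam(Q)/2$.
\end{lemm}
\begin{proof}
Let $\phi$ be an affine function with $|\phi| \le 1$ on $Q$.
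The polynomial $P(X, w) = \prod_{G(\la) = w} (X - \phi(\la))$ is holomorphic in $w$, and bounded by $2^D$ for $|X| \le 1$.
If $\| G \| \le \theta \le 2^{-D-1}$ on $E$, the Schwarz lemma gives $|P(\phi(\la), 0)| \le 2^{D + 1} \theta$ for $\la \in E$.
So the connected set $\phi(E)$ is covered by $D$ disks of radius $(2^{D + 1} \theta)^{1/D}$.
Its diameter is at most $1/2$ when $\theta$ is small, and the lemma follows by varying $\phi$.
\end{proof}

The next lemma is a form of the distortion estimates in~\cite{Prz98,PRo98}.
\begin{lemm}\label{l:gap}
For each $f$ and $D$ there is $C > 1$ such that the following holds for all small $s$, all $\tau \in (0, 1)$ and all $y \in \CC$.
Let $W'$ be a simply connected pull-back of $B(y, s)$ by $f^j$, on which $f^j$ has degree at most $D$, and let $W \subset W'$ be a pull-back of $B(y, (1 - \tau)s)$ by $f^j$.
Then $\diam(W) \le (C/\tau)^C \dist(W, \partial W')$.
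\end{lemm}
\begin{proof}
In uniformizing coordinates $f^j|_{W'}$ is a Blaschke product, and at each point of $W$ one of its factors has modulus at most $1 - \tau/D$.
So the hyperbolic diameter of $W$ in $W'$ is at most $2D \ln(2D/\tau)$.
Fix two distinct cycles of period at least two.
As $s$ is small, $W'$ avoids one of them, so its complement has definite diameter.
By the Koebe theorem the hyperbolic distance between $x, x' \in W'$ is then at least a constant times $\ln(1 + \dist(x, x')/\dist(x, \partial W'))$.
The two bounds give the result.
\end{proof}

\section{Backward stability}
In this section $f$ is an arbitrary rational map of degree at least two.

\begin{prop}\label{p:stability}
For each $\eta > 0$ there is $\eps > 0$ such that for every large $n$, every $y \in J$ and every $j \le n$, each pull-back of $B(y, e^{-\eta n})$ by $f^j$ has diameter at most $e^{-\eps n}$.
\end{prop}

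We approximate the pull-backs from inside by round balls, and we follow all initial radii at once.
Besides Lemma~\ref{l:recurrence}, the only dynamical input is that no iterate of $f$ maps a small ball centered in $J$ into itself.

\begin{proof}
Fix a backward orbit $y = y_0, y_1, \ldots, y_n$.
After moving $y$ slightly in $J$ and reducing $\eta$, we may assume that no $y_j$ is critical.
Let $\theta > 0$ be a small number depending only on $f$ and $\eta$, to be specified in parts~3 and~4.

By Lemma~\ref{l:recurrence} there is a large $S$ such that, for large $n$, at most $\theta n$ indices $j \in [1, n]$ satisfy $p(y_j) > S$.
Call these indices \emph{deep} and the others \emph{shallow}.
Choose $u_* \ge 1$ so that for each $x \in J$ with $p(x) \le S$, the map $f$ multiplies distances in $B(x, e^{-u_*})$ by factors between $e^{-\theta} |f'(x)|$ and $e^{\theta} |f'(x)|$.
Partition $J$ into finitely many \emph{cells} of diameter at most $e^{-u_* - 2}$.
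The \emph{site} of a shallow index $j$ is the cell containing $y_j$.
The site of a deep index $j$ is the critical point nearest to $y_j$.

\partn{1}
Let $C_0 \ge 1$ be a large constant depending only on $f$.
If $j$ is deep and $\ell$ is the local degree of $f$ at its site, put
$$ s_j = p(y_j) - 2, \quad b_j = \ell (s_j - C_0), \quad \Phi_j(u) = s_j + \max \{ (u - b_j)/\ell, \, u - b_j \}. $$
If $j$ is shallow, put
$$ s_j = u_*, \quad b_j = u_* - \ln |f'(y_j)| - \theta, \quad \Phi_j(u) = s_j + \max \{ 0, \, u - b_j \}. $$
In the deep case, $\Phi_j(u)$ exceeds $\max \{ u/\ell, u - (\ell - 1) p(y_j) \}$ by an amount between $C_0$ and $d(C_0 + 2)$.
Since $f$ is an $\ell$-th power in local coordinates at the site, the following two properties hold in this case; in the shallow case they hold by the choice of $u_*$.
First, for all $u \ge 0$ we have $\Phi_j(u) \ge 1$ and
\begin{equation}\label{e:inner}
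f(B(y_j, e^{-\Phi_j(u)})) \subset B(y_{j - 1}, e^{-u}).
\end{equation}
Second, when $u$ exceeds a constant independent of $n$, the pull-back $W$ of $B(y_{j - 1}, e^{-u})$ by $f$ that contains $y_j$ satisfies
\begin{equation}\label{e:outer}
W \subset B(y_j, e^{-\Phi_j(u) + e_j}).
\end{equation}
Here $e_j = 2\theta$ for shallow $j$, and $e_j = C_1$ for deep $j$, with $C_1$ depending only on $f$.

For $t \ge 0$ put $u_0(t) = t$ and $u_j(t) = \Phi_j(u_{j - 1}(t))$.
These functions are continuous, non-decreasing and piecewise affine.
Let $t_j$ be the largest $t$ with $u_{j - 1}(t) \le b_j$, or $-\infty$ if there is none.
For $t \le t_j$ we have $u_j(t) \le s_j$, and for $t > t_j$ the function $\Phi_j$ has slope $1$ at $u_{j - 1}(t)$.

\partn{2}
Let $i < j$ have the same site and let $t \le t_j$.
By~\eqref{e:inner}, $f^{j - i}$ maps $B(y_j, e^{-u_j(t)})$ into $B(y_i, e^{-u_i(t)})$.
Since $y_j \in J$, Montel's theorem shows that the second ball is not contained in the first.
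It follows that
\begin{align}
u_i(t) & \le u_* + 2 && \text{if $i$ and $j$ are shallow,} \label{e:shallow} \\
u_j(t) & \ge \min \{ u_i(t), s_i \} - 2 && \text{if $i$ and $j$ are deep.} \label{e:deep}
\end{align}
Indeed, in the first case $u_j(t) = u_*$ and $\dist(y_i, y_j) \le e^{-u_* - 2}$.
If~\eqref{e:deep} failed, then the distances from $y_i$ and $y_j$ to their site, and the radius $e^{-u_i(t)}$, would all be at most $e^{-u_j(t) - 2}$.

\partn{3}
Put $\kappa = \eta/(2d + 1)$ and $\Delta = \kappa n$.
Define
$$ N_0 = 0, \qquad N_{l + 1} = N_l + C_f (1 + 8 d^{N_l + 2}/\kappa), \qquad \gamma_* = d^{-N_{2d - 2}}, $$
and assume $\theta \le \gamma_* \kappa/(16 d^2)$.
We claim that for large $n$ every index with $t_j > 2d\Delta$ is deep, and that there are at most $N_{2d - 2}$ such indices.

Suppose we have a set $\cC$ of $l$ critical points such that, for $a = (l + 1)\Delta$, at most $N_l$ indices with site in $\cC$ satisfy $t_j > a$.
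This is so for $l = 0$.
Let $\cR$ be the set of indices whose site is not in $\cC$.
If $t_j \le a + \Delta$ for every $j \in \cR$, the claim follows.
Otherwise we show that a critical point can be added to $\cC$ so that the same property holds for $l + 1$.
As $f$ has at most $2d - 2$ critical points, this will prove the claim.

Put $\tau_0 = a$.
As long as $\tau_{q - 1} < a + \Delta$, let $j_q$ be the least index in $\cR$ with $t_{j_q} > \tau_{q - 1}$, and put $\tau_q = \min \{ t_{j_q}, a + \Delta \}$.
The indices $j_q$ increase, and the intervals $I_q = [\tau_{q - 1}, \tau_q]$ tile $[a, a + \Delta]$.
Put $\gamma = d^{-N_l}$.
For $j < j_q$ the slope of $u_j$ on $[\tau_{q - 1}, \infty)$ is at least $\gamma$.

Suppose $j_q$ is shallow.
Since $0 \le u_{j_q - 1} \le b_{j_q}$ on $I_q$, we have $|I_q| \le b_{j_q}/\gamma$.
If $q' > q$ and $j_{q'}$ has the same site as $j_q$, then~\eqref{e:shallow} gives
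$$ u_* + \gamma (\tau_{q'} - \tau_q) \le u_{j_q}(\tau_{q'}) \le u_* + 2. $$
So the total length of the intervals $I_q$ with $j_q$ shallow is bounded independently of $n$.
For large $n$ there is therefore a critical point $c \notin \cC$ such that the intervals $I_q$ for which $j_q$ has site $c$ have total length at least $\Delta/(4d)$.

For these $q$ put $w_q = u_{j_q}(\tau_q)$, so $w_q \le s_{j_q}$.
The slope of $u_{j_q}$ on $I_q$ is at least $\gamma/d$, hence $w_q \ge \gamma |I_q|/d$.
If $q < q'$ are two of them, then~\eqref{e:deep} at $t = \tau_{q' - 1}$ gives
$$ w_{q'} \ge w_q - 2 + \gamma |I_{q'}|/d. $$
There are at most $\theta n$ deep indices, so the last of these $q$ satisfies
$$ w_q \ge \gamma \Delta/(4d^2) - 2\theta n \ge \gamma \Delta/(8d^2). $$
Now let $j$ be any index with site $c$ and $t_j > a + \Delta$.
Then $j \ge j_q$, and $p(y_j) = s_j + 2 \ge w_q$: this is clear if $j = j_q$, and otherwise it follows from~\eqref{e:deep} at $t = a + \Delta$.
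By Lemma~\ref{l:recurrence} there are at most $N_{l + 1} - N_l$ such indices.
Thus $c$ can be added to $\cC$.

\partn{4}
By the claim, each $u_j$ has slope at least $\gamma_*$ on $[2d\Delta, \infty)$, so $u_j(\eta n) \ge \gamma_* \kappa n$.
Assume also that $(2 + C_1)\theta \le \gamma_* \kappa/2$, so that $e_1 + \cdots + e_n \le \gamma_* \kappa n/2$.
Each $\Phi_j$ is $1$-Lipschitz.
By~\eqref{e:outer} and induction, the pull-back of $B(y, e^{-\eta n})$ by $f^j$ that contains $y_j$ lies in the ball around $y_j$ of radius
$$ \exp(-u_j(\eta n) + e_1 + \cdots + e_j) \le \exp(-\gamma_* \kappa n/2). $$
The proposition follows with $\eps = \gamma_* \kappa/4$.
\end{proof}

\section{Exponential activity}\label{s:active}
\begin{proof}[Proof of Theorem~\ref{t:active}]
Put $f = f_0$, and choose $a$ and $\delta_0$ so that~\eqref{e:active} holds for all the marked critical points involved.

\partn{1}
We first show that every free critical point lies in $J$.
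Otherwise its critical value $v$ lies in a parabolic basin, or is eventually mapped into a rotation domain.
In either case there is $q \ge 1$ with $|(f^q)'(f^s(v))| \le e^{aq/4}$ for all $s \ge 0$.
So $f^q$ is $e^{aq/2}$-Lipschitz on balls of a fixed radius around the points $f^s(v)$.
As $f_\la^q$ is within $O(|\la|)$ of $f^q$, induction gives
$$ \dist(f_\la^n(v(\la)), f^n(v)) = O(|\la| e^{an/2}) $$
as long as the right side is small.
This contradicts~\eqref{e:active}.

\partn{2}
Let $\eps_0$ be given by Proposition~\ref{p:stability} for $\eta = a/2$, put $\eps = \eps_0/(2d)$, and fix an integer $D \ge 2C_f(1 + 1/\eps)$.
Let $n_0$ be a large integer.
Then choose $\delta < \delta_0/4$ so small that $B(J, 2\delta)$ avoids the orbits of the attracted critical points, and that the pull-backs of balls of radius $2\delta$ by at most $n_0$ iterates are simply connected and of diameter at most $e^{-\eps n_0}$.

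Fix $x \in J$ and $N \ge 1$.
For $0 \le j \le N$ let $W_j(s)$ be the pull-back of $B(f^N(x), s)$ by $f^j$ that contains $f^{N - j}(x)$.
Put $s_j = \delta (1 + \frac{1}{j + 1})$ and $W_j = W_j(s_j)$.
Call $j \ge 1$ \emph{critical} if $W_j$ contains a critical point, which is then in $J$.
We prove by induction on $j$:
\begin{quote}
If at most $D$ indices smaller than $j$ are critical, then $W_j$ is simply connected, and if in addition $j$ is critical, then $\diam(W_j) \le e^{-\eps j}$.
\end{quote}
Only the case of a critical index $j = n + 1 > n_0$ needs an argument.
Let $v \in W_n(s_{n + 1})$ be the image of a critical point in $W_{n + 1}$.
By the induction hypothesis, for $i \le n$ and $s \le s_n$ the set $W_i(s)$ is simply connected and $f^i$ has degree at most $d^D$ on it.
Divide $[s_{n + 1}, s_n]$ into equal parts by points $s_n = t_0 > t_1 > \cdots > t_{n + 1} = s_{n + 1}$.

Take $\la$ as in~\eqref{e:active}, and let $C$ be a constant such that $f_\la$ is within $C|\la|$ of $f$ and $v(\la)$ is within $C|\la|$ of $v$.
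Suppose that
$$ \dist(W_i(t_{i + 1}), \partial W_i(t_i)) > C e^{-an} \quad \text{for every } i \le n. $$
Then $v(\la) \in W_n(t_n)$.
Also, $f$ maps $W_i(t_i)$ onto $W_{i - 1}(t_i)$, so $f_\la$ maps it into $W_{i - 1}(t_{i - 1})$.
Thus $f_\la^n(v(\la))$ and $f^n(v)$ both lie in $B(f^N(x), 2\delta)$, contrary to~\eqref{e:active}.

So the inequality fails for some $i \le n$.
Since $1 - t_{i + 1}/t_i \ge (n + 2)^{-3}/2$ and $n_0$ is large, Lemma~\ref{l:gap} gives $\diam(W_i(s_{n + 1})) < e^{-an/2}$.
By Proposition~\ref{p:stability} we get $\diam(W_n(s_{n + 1})) \le e^{-\eps_0 n}$.
Hence $W_{n + 1}$ is simply connected and has diameter at most $e^{-\eps (n + 1)}$.
This completes the induction.

\partn{3}
By part~2, each of the first $D + 1$ critical indices $j$ satisfies $p(f^{N - j}(x)) \ge \eps j$.
So if $S_\eps(x, N) \le D$, there are at most $D$ critical indices and $\deg_\delta(x, N) \le d^D$.
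By Lemma~\ref{l:recurrence} and the choice of $D$, the set of such $N$ has lower density at least $1/2$.
Thus $f$ is TCE.
\end{proof}

\section{Puzzles}\label{s:puzzle}
In this section and the next, $f$ and $\Lambda$ are as in Theorem~\ref{t:large scale}, $r_0$ and $\chi$ are as in~\S\ref{ss:TCE}, and $v_i = v_i(0)$.
We shrink $\Lambda$ finitely many times without changing notation.

\subsection{The Fatou set}
Choose small closed disks around the attracting periodic points, whose union is mapped into its own interior.
Let $U$ be the complement of a high iterated preimage of this union, and put
$$ U_1 := f^{-1}(U) \quad \text{and} \quad Y := \CC \setminus U_1. $$
Then $\overline{U_1} \subset U$, and we may assume that $\overline{U}$ is contained in $B(J, r_0/2)$ and avoids the orbits of the attracted critical points.
If $J = \CC$, then $U = \CC$ and $Y$ is empty.

\begin{lemm}\label{l:Fatou}
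There are $\delta_1 > 0$, a holomorphic map $\Psi : \Lambda \to \C^{m - k}$ that vanishes at $0$ and depends only on $f_\la$, and smooth embeddings $H_\la$ of a neighborhood of $Y$ in $\CC$, holomorphic in $\la$ and with $H_0$ the identity, such that:
\begin{enumerate}
\item[1.]
$f_\la \circ H_\la = H_\la \circ f$ near $\partial U_1$.
\item[2.]
If $\Psi(\la) = 0$, then $H_\la$ is holomorphic and this equation holds on $Y$.
\item[3.]
If $\Psi(\la) = 0$ and $f$ is conjugate to $f_\la$ by a M\"obius map within $\delta_1$ of the identity, then $\la = 0$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $c$ be an attracted critical point of multiplicity $\mu$, and let $c_\la$ be the family of $\mu$ critical points of $f_\la$ near $c$.
For a holomorphic function $\psi_\la$ defined near $c$, consider the condition
\begin{equation}\label{e:invariants}
\psi_\la(c') = \psi_0(c) \quad \text{for every } c' \in c_\la.
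\end{equation}
It amounts to the vanishing of $\mu$ holomorphic functions of $f_\la$, the first $\mu$ power sums of the differences $\psi_\la(c') - \psi_0(c)$.
We now specify $\psi_\la$.
Choose a point $w$ in each attracting cycle, and for each $c$ in its basin an integer $t \ge 1$ such that $f^t(c)$ is close to $w$.

If the multiplier is non-zero, let $\phi_\la$ be a Koenigs coordinate at the continuation of $w$, and put $\psi_\la = \phi_\la \circ f_\la^t$.
Some critical point $c$ in the basin never lands on the cycle, so $\psi_0(c) \neq 0$.
Normalize $\phi_\la$ so that the first power sum of this point vanishes identically, and replace that function by the variation of the multiplier.

Suppose the cycle is super-attracting, and let $\ell$ be the local degree of its return map.
Delete the terms of degree less than $\ell$ from the Taylor series of the return map of $f_\la$ at the continuation of $w$, and let $\phi_\la$ be a B\"ottcher coordinate of the resulting germ, holomorphic in $\la$.
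If $c$ is not on the cycle, put $\psi_\la = \phi_\la \circ f_\la^t$.
If it is, let $\psi_\la$ be $f_\la$ minus the continuation of the periodic point $f(c)$, in a local coordinate.

For $\Poly_d$ omit the equations of the critical point $\infty$, which hold identically.
For $\Rat_d$ add the displacements of three repelling periodic points.
In both cases we have $m - k$ functions, and we let $\Psi$ be the map they form.
A conjugacy as in part~3 fixes the three periodic points, or in the polynomial case is a rotation of order dividing $d - 1$.
For small $\delta_1$ it is the identity, which gives part~3.

Suppose $\Psi(\la) = 0$.
By the Riemann-Hurwitz formula, if $f_\la$ takes a single value on $c_\la$, then $c_\la$ is a single point of multiplicity $\mu$.
In particular the super-attracting cycles keep their local degrees.
So in all cases $H_\la = \phi_\la^{-1} \circ \phi_0$ conjugates the return maps near $w$.
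Extend it backward along orbits, by taking the solution of $f_\la \circ H_\la = H_\la \circ f$ that is close to the identity.
At a critical point $c$ this is possible provided $f_\la(c_\la) = \{ H_\la(f(c)) \}$.
For $c$ on a cycle this is~\eqref{e:invariants}.
For the other $c$ it follows from~\eqref{e:invariants}, because $H_\la$ is already a conjugacy along the orbit of $f(c)$, so $H_\la(f(c))$ is the only point near $f(c)$ that $f_\la^{t - 1}$ maps to $H_\la(f^t(c))$.
As $Y$ is a compact subset of the basins, finitely many steps define $H_\la$ near $Y$.

Locally in $z$ this construction makes sense for every small $\la$: at a regular point use the implicit function theorem, and at a critical point solve the equation on a small circle and take the Cauchy integral.
The resulting local maps are holomorphic in $(\la, z)$, and agree with $H_\la$ when $\Psi(\la) = 0$.
Glue them by a partition of unity in $z$, using an affine coordinate in which $\infty \in J$.
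Do this first near $\CC \setminus U$, and then use near $\partial U_1$ only the solution of the equation in part~1.
The result is $C^1$ close to the identity, so it is an embedding for small $\la$.
\end{proof}

Let $D$ be given by Lemma~\ref{l:good times} for $\theta = 1/(4k)$, and call $n$ \emph{good for $x$} if $\deg_{r_0}(x, n) \le D$.
Fix
$$ 0 < \delta < \min \{ \delta_1/2, \ \theta(D) r_0/10 \}. $$

\subsection{Nice sets}
\begin{lemm}\label{l:nice}
Let $Z \subset J$ be finite.
There is a finite union $V$ of arbitrarily small simply connected domains, each meeting $J$ and with pairwise disjoint closures, such that the orbit of each point of $Z$ enters $V$, and such that $f^s(\partial V) \cap \overline{V} = \emptyset$ for every $s \ge 1$.
\end{lemm}
\begin{proof}
Passing to forward iterates, we may assume that the points of $Z$ lie in distinct grand orbits.
Choose a small $\rho > 0$ and $b > 1$ close to $1$, so that for each periodic $z \in Z$ the local inverse of the return map sends $B(z, b^3 \rho)$ into $B(z, \rho)$.
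Let $n$ be a large multiple of the periods.
For $1 \le t \le b^3$ let $B_t(z)$ be the pull-back of $B(f^n(z), t\rho)$ by $f^n$ containing $z$, and put $B_t = \bigcup_{z \in Z} B_t(z)$.
The sets $B_t(z)$ shrink to $z$ as $n \to \infty$.

We claim that for large $n$ and $t \in \{ 1, b^2 \}$, if $W$ is a pull-back of $B_{b^3}(z')$ by $f^s$, with $s \ge 1$, and $W$ meets $B_t(z)$, then $W \subset B_{bt}(z)$.
By~\eqref{e:ESC} we have $\diam(f^n(W)) \le e^{-\chi s}$, which proves the claim when $e^{-\chi s} < (b - 1)\rho$.
For the finitely many remaining $s$ and for large $n$, we must have $f^s(z) = z'$ and $z \in W$.
Then $z = z'$ is periodic and $W \subset B_1(z)$.

Put $E_t^S = B_t \cup \bigcup_{s = 1}^S f^{-s}(B_{b^2})$, so that $E_t^{S + 1} = B_t \cup f^{-1}(E_{b^2}^S)$.
The claim gives the following two statements by simultaneous induction on $S$: the component of $E_t^S$ containing $z \in Z$ lies in $B_{bt}(z)$; and every component of $E_{b^2}^S$ lies in a pull-back of some $B_{b^3}(z')$ by some $f^s$ with $s \ge 0$.

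So the component of $\bigcup_S E_1^S$ containing $z$ lies in $B_b(z)$, and its boundary is disjoint from $f^{-s}(B_{b^2})$ for all $s \ge 1$.
Let $V(z)$ be obtained by filling the holes of this component in the simply connected domain $B_b(z)$.
As $\overline{B_b} \subset B_{b^2}$, the union of the sets $V(z)$ has the required properties.
\end{proof}

Take $Z$ containing $v_1, \ldots, v_k$.
Take $V \subset U_1$ as in the lemma, so small that its components and all their pull-backs are simply connected and of diameter at most $\delta$.
We call
$$ K := \{ x \in \CC : f^s(x) \notin V \text{ for all } s \ge 0 \} $$
a \emph{cutting set}.
It is compact and forward invariant, it contains $Y$ and $\partial V$, and it is disjoint from $Z$ and from $\Crit'(f)$.
The sets $K_n := f^{-n}(K)$ increase, and the components of $\CC \setminus K_n$ are the \emph{pieces of depth $n$}.

Since $\partial V$ never enters $V$, the time $s$ of first entry to $V$ is constant on a piece of depth $0$, and the piece is a pull-back of a component of $V$ by $f^s$.
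So each piece of depth $n$ is simply connected, meets $J$, and has diameter at most $\min \{ \delta, e^{-\chi n} \}$.
Moreover:
\begin{equation}\label{e:dichotomy}
\text{if a piece $W$ of depth $n + 1$ is not of depth $n$, then $\overline{f^n(W)} \cap K = \emptyset$.}
\end{equation}
Indeed, $K_1 \setminus K \subset V$, so $f^n(W)$ is a piece of depth $1$ contained in $V$.
Its boundary is mapped into $\partial V$ by a positive iterate, and therefore does not meet $\partial V$.

\subsection{Motion of the pieces}
\begin{lemm}\label{l:motion}
Let $K$ be a cutting set.
There is a holomorphic motion $(h_\la)_{\la \in \Lambda}$ of $\CC$, within $\delta$ of the identity, such that $h_\la = H_\la$ on $Y$ and $f_\la \circ h_\la = h_\la \circ f$ on $K \cap \overline{U_1}$.
\end{lemm}
\begin{proof}
The compact set $K \cap \overline{U_1}$ contains no critical point.
Hence balls of a small fixed radius pull back univalently along orbit segments in this set, and by~\eqref{e:ESC} the derivative grows exponentially along such segments.
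The usual proof of structural stability now applies.
Consider continuous maps $h : K \to \CC$ that are close to the identity and equal to $H_\la$ on $Y$.
Replace $h$ on $K \cap \overline{U_1}$ by the solution $h'$ of $f_\la \circ h' = h \circ f$ that is close to the identity.
By part~1 of Lemma~\ref{l:Fatou}, $h'$ agrees with $H_\la$ near $\partial U_1$.
In an adapted metric this operation is a contraction, and its fixed point $h_\la$ is holomorphic in $\la$.

Suppose $h_\la(x) = h_\la(x')$.
Then the orbits of $x$ and $x'$ remain close and have equal images under $h_\la$, until they reach the neighborhood of $Y$ where $h_\la = H_\la$ is injective.
If they do reach it, then $x = x'$ because $f$ is locally injective near $K \cap \overline{U_1}$.
If they do not, then $x = x'$ by expansion.
So $h_\la$ is a holomorphic motion of $K$.
Over a smaller ball it extends to a holomorphic motion of $\CC$, by the theorem of Bers and Royden~\cite{BR86}; see~\cite{Mit00} for several parameters.
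\end{proof}

Put $K(\la) = h_\la(K)$.
Equivariance on $\partial U_1$ gives $f_\la^{-1}(h_\la(U)) = h_\la(U_1)$, and hence $f_\la(K(\la)) \subset K(\la)$.
Shrink $\Lambda$ so that $\| \Psi \| < 1$, so that $v_i(\la) \notin K(\la)$, and so that the $v_i(\la)$ are the only critical values of $f_\la$ in $h_\la(\overline{U})$.

Call $K$ \emph{admissible} if the orbits of $v_1, \ldots, v_k$ under $f$ never meet $K$.
In this case let $X_n^i$ be the piece of depth $n$ containing $v_i$.
The \emph{parapuzzle piece} $P_n$ is the component containing $0$ of the open set
$$ \{ \la \in \Lambda : \| \Psi(\la) \| < 2^{-n} \text{ and } \xi_n^i(\la) \notin K(\la) \text{ for } i = 1, \ldots, k \}. $$
Thus $\Lambda = P_0 \supset P_1 \supset \cdots$.
Put $h_{0, \la} = h_\la$.

\begin{lemm}\label{l:lifts}
Let $K$ be admissible.
For $n \ge 0$ and $\la \in P_n$ there is a homeomorphism $h_{n + 1, \la}$ of $\CC$, continuous in $\la$ and equal to the identity for $\la = 0$, such that:
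\begin{enumerate}
\item[1.]
$h_{n + 1, \la} = h_{n, \la}$ on $K_n$, and $h_{n + 1, \la}(W) = h_{n, \la}(W)$ for each piece $W$ of depth $n$.
\item[2.]
$h_{n + 1, \la}(K_{n + 1}) = f_\la^{-(n + 1)}(K(\la))$, and $f_\la \circ h_{n + 1, \la} = h_{n, \la} \circ f$ on $K_{n + 1} \cap \overline{U_1}$.
\item[3.]
For each piece $W$ of depth $n + 1$, the map $f_\la : h_{n + 1, \la}(W) \to h_{n, \la}(f(W))$ is proper and has the same degree as $f|_W$.
\end{enumerate}
Moreover $v_i(\la) \in h_{n, \la}(X_n^i)$ for $\la \in P_n$.
\end{lemm}
\begin{proof}
Suppose $h_{n, \la}$ has been constructed.
For $\la \in P_n$ the point $v_i(\la)$ avoids $h_{n, \la}(K_n)$, so the last assertion holds because $P_n$ is connected.
In each of the pieces $X_n^i$ choose a closed round disk, with respect to a fixed Riemann map and with radius depending continuously on $\la \in P_n$, so that the union $\Delta_\la$ of these disks has all the points $v_i$ and $h_{n, \la}^{-1}(v_i(\la))$ in its interior.
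Put $A_\la = \overline{U} \setminus \operatorname{int} \Delta_\la$.

The map $f$ is a covering over $A_\la$, and $f_\la$ is a covering over $h_{n, \la}(A_\la)$.
Lifting the isotopy along a path from $0$ to $\la$ in $P_n$, we obtain a homeomorphism
$$ h_{n + 1, \la} : f^{-1}(A_\la) \to f_\la^{-1}(h_{n, \la}(A_\la)) \quad \text{with} \quad f_\la \circ h_{n + 1, \la} = h_{n, \la} \circ f. $$
On $K_n \cap \overline{U_1}$ the map $h_{n, \la}$ solves the same equation, so the two agree there by uniqueness of path lifting.
The set $f^{-1}(\Delta_\la)$ is a finite union of disjoint closed Jordan disks, each inside a piece of depth $n + 1$.
So every point of $f^{-1}(A_\la)$ can be joined to $K$ within $f^{-1}(A_\la)$, and the lift does not depend on the path in $P_n$.

Extend $h_{n + 1, \la}$ to $Y$ by $h_\la$.
Extend it to each disk of $f^{-1}(\Delta_\la)$ by means of Riemann maps and the conformally natural extension of circle homeomorphisms~\cite{DE86}.
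This extension depends continuously on the parametrized boundary curves, and it is the identity for $\la = 0$.
The equality $h_{n + 1, \la}(W) = h_{n, \la}(W)$ in part~1 holds by continuity in $\la$.
Parts~2 and~3 follow from the lifting equation, the degree being computed at a point outside $\Delta_\la$.
\end{proof}

\section{Parapuzzles}
We now show that the parapuzzle pieces of an admissible cutting set $K$ shrink, and we bound the degrees of the maps they carry.
Theorem~\ref{t:large scale} is deduced at the end of the section.

\begin{lemm}\label{l:boundary}
If $l < n$ and $X_n^i \neq X_l^i$, then $\xi_l^i(\la) \notin K(\la)$ for every $\la \in \Lambda \cap \overline{P_n}$.
\end{lemm}
\begin{proof}
Choose $t \in [l, n)$ with $X_{t + 1}^i \ne X_t^i$, and put $X = f^t(X_{t + 1}^i)$.
By Lemma~\ref{l:lifts} we have $\xi_t^i(\la) \in h_{1, \la}(X)$ on $P_n$.
As $h_{1, \la}$ is defined on all of $\Lambda$, we get $\xi_t^i(\la) \in h_{1, \la}(\overline{X})$ on $\Lambda \cap \overline{P_n}$.
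By~\eqref{e:dichotomy} this set is disjoint from $K(\la)$, which is forward invariant.
\end{proof}

\begin{lemm}\label{l:shrink}
The diameter of $P_n$ tends to $0$.
\end{lemm}
\begin{proof}
The pieces $X_n^i$ shrink to points, so Lemma~\ref{l:boundary} shows that for each $l$ we have $\Lambda \cap \overline{P_n} \subset P_l$ for large $n$.
If the lemma were false, the connected sets $P_n$ would all meet a small sphere around $0$, and hence some $\la \ne 0$ would belong to all of them.
Put $g = f_\la$ and $h_n = h_{n, \la}$.
Since $\Psi(\la) = 0$, the equation $g \circ h_{n + 1} = h_n \circ f$ holds on all of $K_{n + 1}$.
So for every $z$, the points $f^n(z)$ and $h_0^{-1}(g^n(h_{n'}(z)))$ are equal or lie in the same piece of depth $0$, whenever $n' \ge n$.
Therefore
\begin{equation}\label{e:approximate}
\dist(g^n(h_{n'}(z)), f^n(z)) \le 2\delta \quad \text{for } n' \ge n \ge 0.
\end{equation}

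We show that the pieces of $g$ shrink.
Fix $x \in J$.
Let $B_n$ be the pull-back of $B(f^n(x), r_0)$ by $f^n$ containing $x$, and $B_n'$ the pull-back of $B(f^n(x), r_0/2)$ by $g^n$ containing $h_n(x)$.
If $x$ lies in a piece $W$ of depth $n$, then $h_n(W) \subset B_n'$ by~\eqref{e:approximate}.
Whether or not it does, $h_{n'}(x) \in B_n'$ for all $n' \ge n$.
Again by~\eqref{e:approximate}, we have $h_n^{-1}(B_n') \subset B_n$ and $B_n' \subset B(x, 1/2)$.

The ball $B(f^n(x), r_0/4)$ contains infinitely many points of $K$.
Choose one of them, $w$, such that $h_0(w)$ is not a critical value of $g^n$.
The map $h_n^{-1}$ injects $B_n' \cap g^{-n}(h_0(w))$ into $B_n \cap f^{-n}(w)$.
So $g^n$ has degree at most $D$ on $B_n'$ when $n$ is good for $x$.

Fix $s$ with $e^{-\chi s} \le \delta$.
For $n' \ge n + s$, \eqref{e:ESC} and~\eqref{e:approximate} show that $g^n(B_{n'}')$ lies within $3\delta$ of $f^n(x)$, and hence that $B_{n'}' \subset B_n'$.
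If $n$ is good for $x$, then Lemma~\ref{l:Schwarz} and the choice of $\delta$ give $\diam(B_{n'}') \le \diam(B_n')/2$ in the coordinate $\zeta_x$.
At least three quarters of the integers in each interval $[1, N]$ are good for $x$, so $\diam(B_n') \to 0$ uniformly in $x \in J$.
As every piece meets $J$, the maximal diameter of $h_n(W)$ over the pieces $W$ of depth $n$ tends to $0$.

By part~1 of Lemma~\ref{l:lifts}, both $h_n$ and $h_n^{-1}$ therefore converge uniformly.
The limit $h$ of $h_n$ is an orientation preserving homeomorphism within $2\delta$ of the identity.
It conjugates $f$ to $g$ on the dense set $\bigcup_n K_n$, and so everywhere.
It equals $H_\la$ on $Y$, and every point of the Fatou set eventually enters the interior of $Y$, so $h$ is conformal on the Fatou set.
Fact~\ref{f:rigidity} and part~3 of Lemma~\ref{l:Fatou} give $\la = 0$, a contradiction.
\end{proof}

Let $D_n^i$ be the degree of $f^n$ on $X_n^i$, and put $D_n = D_n^1 \cdots D_n^k$.

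\begin{lemm}\label{l:degree}
There is $A > 0$ such that for every large $n$ the system
\begin{equation}\label{e:system}
\Psi(\la) = 0, \qquad \xi_n^i(\la) = h_\la(f^n(v_i)) \quad (i = 1, \ldots, k)
\end{equation}
has at most $A D_n$ solutions in $P_n$, counted with multiplicity.
\end{lemm}
\begin{proof}
By Lemma~\ref{l:shrink} we may assume that $P_n$ is relatively compact in $\Lambda$.
The system has no solution on $\partial P_n$, so its solutions in $P_n$ form a compact analytic set, which is finite.
Let $M_n$ be their number with multiplicity.
We prove that $M_{n + 1}/D_{n + 1} \le M_n/D_n$.

\partn{1}
Fix $n$, and for each $i$ work in the coordinate $\zeta_{v_i}$.
Let $l_i$ be the least integer with $X_{l_i}^i = X_n^i$, and put $W^i(\la) = h_{l_i, \la}(X_n^i)$.
This domain is defined wherever $h_{l_i, \la}$ is, and it equals $h_{n, \la}(X_n^i)$ on $P_n$.
Let $R_\la^i : W^i(\la) \to \D$ be the Riemann map that sends $h_{l_i, \la}(v_i)$ to $0$ with positive derivative.
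By Carath\'eodory's kernel theorem, $R_\la^i$ and its inverse depend continuously on $\la$, uniformly on compact sets.

Let $n'$ be $n$ or $n + 1$.
For $\la \in P_n$ let $Z^i(\la)$ be the family of solutions of
$$ f_\la^{n'}(z) = h_\la(f^{n'}(v_i)), \qquad z \in h_{n', \la}(X_{n'}^i), $$
listed with multiplicity.
By Lemma~\ref{l:lifts} it consists of $D_{n'}^i$ points of $W^i(\la)$, and its symmetric functions are holomorphic in $\la$.
For $t \in [0, 1]$ define $F_t = (\Psi, F_t^1, \ldots, F_t^k) : P_n \to \C^m$ by
$$ F_t^i(\la) = \prod_{z \in Z^i(\la)} \left( R_\la^i(v_i(\la)) - t R_\la^i(z) \right). $$

\partn{2}
We show that each $\la_* \in \partial P_n$ has a neighborhood on which none of the maps $F_t$ vanishes.
This is clear if $\| \Psi(\la_*) \| = 2^{-n}$.
Otherwise there is a least $l$ such that $\xi_l^i(\la_*) \in K(\la_*)$ for some $i$, and $1 \le l \le n$.
By minimality $\la_* \in P_{l - 1}$.
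By Lemma~\ref{l:boundary} we have $X_n^i = X_l^i$, so $l_i \le l$.
Hence $W^i$ and $R^i$ are defined and continuous on a full neighborhood of $\la_*$.

Since $v_i(\la_*) \notin W^i(\la_*)$, we have $|R_\la^i(v_i(\la))| \to 1$ as $\la \to \la_*$ in $P_n$.
On the other hand, $f_{\la_*}^{n'}$ maps $\partial W^i(\la_*)$ into $K(\la_*)$, while it maps each accumulation point of $Z^i(\la)$ to $h_{\la_*}(f^{n'}(v_i))$, which is not in $K(\la_*)$.
So these accumulation points lie in $W^i(\la_*)$, and $|R_\la^i|$ stays away from $1$ on $Z^i(\la)$.
Thus $F_t^i \neq 0$ near $\la_*$, for all $t$.

\partn{3}
It follows that $F_0$ and $F_1$ have the same Brouwer degree over $0$.
The degree of $F_0$ is $D_{n'} E$, where $E$ is the degree of
$$ \la \mapsto (\Psi(\la), R_\la^1(v_1(\la)), \ldots, R_\la^k(v_k(\la))), $$
which does not depend on the choice of $n'$.
The function $F_1^i$ is the product of the holomorphic function $\Pi^i(\la) = \prod_{z \in Z^i(\la)} (v_i(\la) - z)$ with a continuous function without zeros.
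So the degree of $F_1$ is the number of zeros of $(\Psi, \Pi^1, \ldots, \Pi^k)$ in $P_n$, each counted with its positive multiplicity.

On $P_{n'}$ we have $v_i(\la) \in h_{n', \la}(X_{n'}^i)$, so there $\Pi^i$ differs locally from $\xi_{n'}^i(\la) - h_\la(f^{n'}(v_i))$ by a non-vanishing holomorphic factor.
Taking $n' = n$ gives $M_n = D_n E$, and taking $n' = n + 1$ gives $M_{n + 1} \le D_{n + 1} E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:large scale}]
\

\partn{1}
For each point of $J^k$ there is a cutting set that avoids its coordinates.
By compactness there are finitely many cutting sets and $\eta \in (0, 1/4)$, such that for each point of $J^k$ one of these sets is at distance at least $2\eta$ from all of its coordinates.
Put $y_n^i = f^n(v_i)$.
We say $n$ is \emph{adapted} to a cutting set $K$ of this family if $n$ is good for each $v_i$ and $\dist(y_n^i, K) \ge 2\eta$ for each $i$.

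At least three quarters of the integers in $[1, N]$ are adapted to some $K$.
A critical orbit that meets $K$ stays in $K$, so only finitely many integers are adapted to a set that is not admissible.
Discard those sets, and take $\Lambda$ and the constant $A$ of Lemma~\ref{l:degree} common to the remaining ones.
Put $D' = A D^k$.

\partn{2}
Let $n$ be large and adapted to $K$.
By Lemma~\ref{l:shrink} the set $\overline{P_n}$ is a compact subset of $\Lambda$ on which $h_\la$ is within $\eta/2$ of the identity.
Let $Q_n$ be the component containing $0$ of
$$ \{ \la : \| \Psi(\la) \| < 2^{-n} \text{ and } \xi_n^i(\la) \in B(y_n^i, \eta) \text{ for } i = 1, \ldots, k \}. $$
It does not meet $\partial P_n$, so $Q_n \subset P_n$ and the map in the statement of the theorem is proper on $Q_n$.
By Rouch\'e's theorem its degree is the number of solutions of~\eqref{e:system} in $Q_n$.
Since $n$ is good for each $v_i$ and $\delta < r_0$, we have $D_n \le D^k$.
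So by Lemma~\ref{l:degree} this degree is at most $D'$.
Using the coordinates $\zeta_{y_n^i}$ and rescaling each factor, we regard the map as a proper map $G_n : Q_n \to \D^m$ with $G_n(0) = 0$.

\partn{3}
Let $s \ge 1$ and $\la \in P_{n + s}$.
Then $\| \Psi(\la) \| < 2^{-s} 2^{-n}$, and $\xi_n^i(\la) \in h_{s, \la}(X)$, where $X$ is the piece of depth $s$ containing $y_n^i$.
We have $\diam(X) \le e^{-\chi s}$, and $h_{s, \la}$ tends uniformly to the identity as $\la \to 0$.
So we can fix $s$ such that, for every large $n$ adapted to $K$, the set $P_{n + s}$ is contained in $Q_n$ and $\| G_n \| \le \theta(D')$ on it.
By Lemma~\ref{l:Schwarz},
\begin{equation}\label{e:halving}
\diam(P_{n + s}) \le \diam(P_n)/2.
\end{equation}

By part~1 there is $\kappa_0 > 0$ such that for each large $N$, at least $\kappa_0 N$ integers in $[1, N]$ are adapted to a single admissible set $K$.
Let $n$ be the largest of them.
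Applying~\eqref{e:halving} to every $s$-th of these integers gives
$$ \diam(Q_n) \le \diam(P_n) = O(2^{-\kappa_0 N/s}). $$
The theorem follows with $Q = Q_n$.
\end{proof}

\section{The mass of parameter balls}\label{s:mass}
\begin{proof}[Proof of Theorem~\ref{t:mass}]
If $k = 0$, then $f$ is hyperbolic and $\sigma_0$ is a volume form, so both conditions hold.
Assume $k \ge 1$.

Suppose the inequality of the theorem holds.
By Lemma~\ref{l:marking} the hypothesis of Lemma~\ref{l:CLN} is satisfied on the space $\Lambda$ of marked maps.
So all the free critical points are exponentially active, and $f$ is TCE by Theorem~\ref{t:active}.

Conversely, suppose $f$ is TCE.
For large $N$ take $n$ and $Q$ from Theorem~\ref{t:large scale}, put $y_i = \xi_n^i(0)$, and let $G : Q \to \D^m$ be the rescaled proper map defined above.
For $i \le k$ and $j \le m - k$ define plurisubharmonic functions on $Q$ by
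\begin{gather*}
u_i(\la) = g_{y_i}(\la, \zeta_{y_i}(\xi_n^i(\la))), \qquad u_i^0(\la) = g_{y_i}(0, \zeta_{y_i}(\xi_n^i(\la))), \\
u_{k + j} = u_{k + j}^0 = |2^n \Psi_j|^2.
\end{gather*}
They are bounded independently of $N$.
Since $\diam(Q) \to 0$, we have $\sup_Q |u_i - u_i^0| \to 0$ as $N \to \infty$.
Fix a smooth function $\phi : \D^m \to [0, 1]$ with compact support that equals $1$ where $\| w \| \le 1/2$.

The measure $dd^c u_1^0 \wedge \cdots \wedge dd^c u_m^0$ is the pull-back by $G$ of a product measure, whose factors are area measures and the restrictions of $\rho_f$ to the balls $B(y_i, \eta)$.
Balls of a fixed radius centered in $J$ have $\rho_f$-mass bounded from below.
So there is $c > 0$ independent of $N$ with
\begin{equation}\label{e:main term}
\int_Q \phi \circ G \; dd^c u_1^0 \wedge \cdots \wedge dd^c u_m^0 \ge 2c.
\end{equation}

To pass from $u_i^0$ to $u_i$ we use the proof of the Chern-Levine-Nirenberg inequality, with cut-off functions pulled back by $G$.
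If $\psi$ is smooth with compact support in $\D^m$, then $\psi \circ G$ has compact support in $Q$, and $\pm dd^c (\psi \circ G) \le C_\psi \, dd^c |G|^2$.
Consider a product of $m$ factors taken among $dd^c u_i$, $dd^c u_i^0$ and $dd^c |G|^2$.
Integrating by parts against such cut-off functions replaces the factors one at a time by $dd^c |G|^2$.
So the mass of the product on $G^{-1}(\operatorname{supp} \phi)$ is at most a constant times $\int_Q (dd^c |G|^2)^m$, which is bounded because $G$ has degree at most $D'$.
One more integration by parts shows that replacing one factor $dd^c u_i^0$ by $dd^c u_i$ changes the integral by $O(\sup_Q |u_i - u_i^0|)$.
Doing this for each $i$ in~\eqref{e:main term} and using~\eqref{e:potential}, we obtain for large $N$
$$ d^{kn} 4^{(m - k)n} \int_Q T_1 \wedge \cdots \wedge T_k \wedge dd^c |\Psi_1|^2 \wedge \cdots \wedge dd^c |\Psi_{m - k}|^2 \ge c. $$

Each $\Psi_j$ is a holomorphic function of $f_\la$, so $dd^c |\Psi_j|^2$ is at most a constant times $\pi^* \beta$.
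The map $\pi$ is Lipschitz and has finite degree, and $n \le N$.
By~\eqref{e:product} there is thus $C > 0$ such that for every large $N$,
$$ \sigma_k(B(f, C e^{-\kappa N})) \ge C^{-1} (d^k 4^{m - k})^{-N}. $$
This gives the desired inequality with $\alpha = \ln(d^k 4^{m - k})/\kappa$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Near $f$ the space $\Rat_d$ is the product of an orbifold chart of the moduli space with an open subset of the M\"obius group, and $L$ depends only on the first factor.
So $\mu_{\bif}$ has finite upper pointwise dimension at the class of $f$ exactly when $\sigma_{2d - 2}$ does at $f$.
This forces $k(f) = 2d - 2$, which for a TCE map is equivalent to $J(f) = \CC$.
Part~1 now follows from Theorem~\ref{t:mass}.

In $\Poly_2$ the measure $\sigma_1$ is a multiple of the harmonic measure of the Mandelbrot set, and $k(f) = 1$ on its boundary.
For these maps the TCE and Collet-Eckmann conditions are equivalent~\cite{PRS03}, which gives part~2.
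\end{proof}

\begin{thebibliography}{AGMV19}

\bibitem[AGMV19]{AGMV19}
M.~Astorg, T.~Gauthier, N.~Mihalache and G.~Vigny, \emph{Collet, Eckmann and the bifurcation measure}, Invent. Math. 217 (2019).

\bibitem[BB07]{BB07}
G.~Bassanelli and F.~Berteloot, \emph{Bifurcation currents in holomorphic dynamics on $\mathbb{P}^k$}, J. Reine Angew. Math. 608 (2007).

\bibitem[BR86]{BR86}
L.~Bers and H.~L. Royden, \emph{Holomorphic families of injections}, Acta Math. 157 (1986).

\bibitem[BH26]{BH26}
F.~Bianchi and Y.~M. He, \emph{Dynamical regularization and the local geometry of bifurcation measures}, arXiv:2612.35111.

\bibitem[BE09]{BE09}
X.~Buff and A.~Epstein, \emph{Bifurcation measure and postcritically finite rational maps}, in Complex dynamics: families and friends, A K Peters, 2009.

\bibitem[BG13]{BG13}
X.~Buff and T.~Gauthier, \emph{Perturbations of flexible Latt\`es maps}, Bull. Soc. Math. France 141 (2013).

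\bibitem[DeM03]{DeM03}
L.~DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and capacity}, Math. Ann. 326 (2003).

\bibitem[DPU96]{DPU96}
M.~Denker, F.~Przytycki and M.~Urba\'nski, \emph{On the transfer operator for rational functions on the Riemann sphere}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[DE86]{DE86}
A.~Douady and C.~J. Earle, \emph{Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986).

\bibitem[DF08]{DF08}
R.~Dujardin and C.~Favre, \emph{Distribution of rational maps with a preperiodic critical point}, Amer. J. Math. 130 (2008).

\bibitem[Gau12]{Gau12}
T.~Gauthier, \emph{Strong bifurcation loci of full Hausdorff dimension}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).

\bibitem[G\'S00]{GS00}
J.~Graczyk and G.~\'Swi\k{a}tek, \emph{Harmonic measure and expansion on the boundary of the connectedness locus}, Invent. Math. 142 (2000).

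\bibitem[Ha\"{\i}01]{Hai01}
P.~Ha\"{\i}ssinsky, \emph{Rigidity and expansion for rational maps}, J. London Math. Soc. 63 (2001).

\bibitem[JX26]{JX26}
Z.~Ji and J.~Xie, \emph{A proof of DAO}, arXiv:2612.28537.

\bibitem[Lev14]{Lev14}
G.~Levin, \emph{Perturbations of weakly expanding critical orbits}, in Frontiers in complex dynamics, Princeton Univ. Press, 2014.

\bibitem[LPS16]{LPS16}
G.~Levin, F.~Przytycki and W.~Shen, \emph{The Lyapunov exponent of holomorphic maps}, Invent. Math. 205 (2016).

\bibitem[Lyu00]{Lyu00}
M.~Lyubich, \emph{Dynamics of quadratic polynomials, III: parapuzzle and SBR measures}, Ast\'erisque 261 (2000).

\bibitem[Mit00]{Mit00}
S.~Mitra, \emph{Teichm\"uller spaces and holomorphic motions}, J. Anal. Math. 81 (2000).

\bibitem[Prz98]{Prz98}
F.~Przytycki, \emph{Iterations of holomorphic Collet-Eckmann maps: conformal and invariant measures}, Trans. Amer. Math. Soc. 350 (1998).

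\bibitem[PRL07]{PRi07}
F.~Przytycki and J.~Rivera-Letelier, \emph{Statistical properties of topological Collet-Eckmann maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).

\bibitem[PRLS03]{PRS03}
F.~Przytycki, J.~Rivera-Letelier and S.~Smirnov, \emph{Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps}, Invent. Math. 151 (2003).

\bibitem[PR98]{PRo98}
F.~Przytycki and S.~Rohde, \emph{Porosity of Collet-Eckmann Julia sets}, Fund. Math. 155 (1998).

\bibitem[PR99]{PRo99}
F.~Przytycki and S.~Rohde, \emph{Rigidity of holomorphic Collet-Eckmann repellers}, Ark. Mat. 37 (1999).

\bibitem[RL00]{Riv00}
J.~Rivera-Letelier, \emph{Rational maps with decay of geometry: rigidity, Thurston's algorithm and local connectivity}, Stony Brook IMS Preprint 2000/9.

\bibitem[RL10]{Riv10}
J.~Rivera-Letelier, \emph{The maximal entropy measure detects non-uniform hyperbolicity}, Math. Res. Lett. 17 (2010).

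\bibitem[Smi00]{Smi00}
S.~Smirnov, \emph{Symbolic dynamics and Collet-Eckmann conditions}, Internat. Math. Res. Notices (2000).

\end{thebibliography}
\end{document}
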